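# A Gap Theorem for the Besicovitch-Stability of Tilings under Arbitrary Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how far a configuration with a density $\varepsilon$ of forbidden patterns can be from a subshift of finite type of $\mathbb Z^d$, when nothing is assumed about the position of the errors. First, we prove a gap theorem: if this distance is $o(\varepsilon^{1-1/d})$, then it is $O(\varepsilon)$. This happens exactly when the subshift has the finite extension property, and it forces periodic points. We then build aperiodic tilings that withstand arbitrary noise, with any rational exponent up to the critical value $1-1/d$ included. This value is therefore the optimal exponent for aperiodic tilings, and there is no other gap. Lastly, we show that linear stability is $\Sigma_1$-complete and that stability under arbitrary noise is $\Pi_3$-complete.

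## 1. Introduction

Let $\mathcal A$ be a finite alphabet and $d\geq2$. A finite set $\mathcal F$ of forbidden patterns defines a subshift of finite type (*SFT*) $\Omega_{\mathcal F}\subset\mathcal A^{\mathbb Z^d}$. Since the work of Berger [Ber66] and Robinson [Rob71], we know that such local rules can exclude every periodic configuration and carry out computations. It is then natural to ask what remains of these global structures when the rules are broken at a small proportion of the sites.

Positive answers have so far relied on the randomness of the errors. For independent errors of rate $\varepsilon$, Durand, Romashchenko and Shen [DRS12] built an aperiodic tileset whose noisy tilings are close to genuine ones for the Besicovitch distance. Gayral and Sablik [GS21] developed this into a quantitative notion of stability, relative to a class of noises, and obtained the speed $O(\varepsilon^{1/3})$ for a Robinson tiling under Bernoulli noise. In [GS22], they placed Bernoulli stability between $\Pi_2$ and $\Pi_4$ in the arithmetical hierarchy. They also asked whether an aperiodic tiling can beat the exponent $\frac{d-1}{2d-1}$ at which their method stops. For thermal noise, see Miękisz and Taati [MT25].

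In this article, we consider the class of *all* invariant noises, also introduced in [GS21]. Stability now says that satisfying most of the rules implies being close to a tiling. In computer science this is a form of local testability, studied for arrays in [BKR16, Ben18]. The requirement is severe, since errors may draw walls between unrelated tilings. It rules out the Robinson tilings, and even the checkerboard.

Denote by $f_{\mathcal F}(\varepsilon)$ the largest distance to $\Omega_{\mathcal F}$ that a density $\varepsilon$ of errors can produce. After setting the framework in Section 2, we prove in Section 3 that every non-empty SFT satisfies
$$
f_{\mathcal F}(\varepsilon)=O(\varepsilon)\qquad\text{or}\qquad\limsup_{\varepsilon\to0}\frac{f_{\mathcal F}(\varepsilon)}{\varepsilon^{1-1/d}}>0
$$
(Theorem 3.2). The first case is equivalent to the finite extension property of Briceño, McGoff and Pavlov [BMP18], which implies periodic points [PS24]. Hence no aperiodic SFT has an exponent larger than $1-1/d$.

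In Section 4, we show that aperiodicity is nevertheless compatible with arbitrary noise. For each rational $\theta\in(0,1-1/d]$, we build a strongly aperiodic SFT with $f_{\mathcal F}(\varepsilon)=\varepsilon^{\theta+o(1)}$ (Theorem 4.1). We know of no earlier aperiodic SFT that is stable in this sense, at any speed. In the plane, the optimal exponent for aperiodic tilings is thus $1/2$. In every dimension, $1-1/d$ exceeds the exponent in the question of [GS22], with no independence assumption.

In Section 5, we combine both results to locate linear stability and stability exactly in the arithmetical hierarchy (Theorems 5.1 and 5.2). These statements concern arbitrary noise, and we make no claim on the complexity of the Bernoulli problem.

The overall picture parallels that of Dehn functions of groups. There, subquadratic implies linear by a theorem of Gromov [Gro87], and Brady and Bridson [BB00] showed that there is no other gap. The growth estimate in Section 3 is modelled on the classical density estimates for minimal surfaces. Section 4 uses the fixed-point method with variable zoom of [DRS12], which goes back to Gács [Gác01]. Deformed or non-regular grids have been used for other purposes in [GaS17, CGPV26]. Here there is no grid at all: at each scale, the macro-tiles sit on an arbitrary net, chosen independently of the other scales.

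## 2. General Framework

We first define the modulus of stability and give its basic properties. We then recall the finite extension property.

### 2.1. Arbitrary Noise and Besicovitch Stability

Distances in $\mathbb Z^d$ refer to the supremum norm $|\cdot|$. We write $B_r(p)$ for the closed ball of radius $r$ around $p$, and $B_r=B_r(0)$. After padding the patterns, we assume $\mathcal F\subset\mathcal A^{B_\rho}$ with $\rho\geq1$, and we call the translates of $B_\rho$ *windows*. A pattern is *locally admissible* if no window inside its domain shows an element of $\mathcal F$. It is *globally admissible* if it occurs in $\Omega_{\mathcal F}$. Unless stated otherwise, $\Omega_{\mathcal F}\neq\emptyset$.

**Definition 2.1 (Defects and Distances).** The set of *defects* of $x\in\mathcal A^{\mathbb Z^d}$ is the set $D(x)$ of centres of the windows on which $x$ shows a forbidden pattern. We denote by $\Delta(x,y)$ the set of sites where $x$ and $y$ differ, and by $d_H(x,y)$ its upper density along the balls $B_n$.

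For a stationary random set $S$, put $\operatorname{dens}S=\mathbb P(0\in S)$. The Besicovitch distance $d_B(\mu,\nu)$ between two invariant measures is the infimum of $\operatorname{dens}\Delta(x,y)$ over their stationary couplings.

**Definition 2.2 (Modulus of Stability).** Let $\mathcal M_{\mathcal F}$ be the set of invariant probability measures on $\Omega_{\mathcal F}$. For $\varepsilon\geq0$, define
$$
f(\varepsilon)=f_{\mathcal F}(\varepsilon):=\sup\{d_B(\mu,\mathcal M_{\mathcal F}):\ \mu\text{ invariant},\ \mu(0\in D)\leq\varepsilon\}.
$$
The SFT is *stable* if $f(\varepsilon)\to0$ as $\varepsilon\to0$, and *linearly stable* if $f(\varepsilon)=O(\varepsilon)$.

In [GS21], a noise is a random set of obscured sites, around which the rules are suspended. We can always obscure the defects, and conversely every defect has an obscured site in its window. So Definition 2.2 is their stability on the class of all noises, up to a factor $|B_\rho|$ on $\varepsilon$. This notion is invariant under conjugacy [GS21, Section 3.2], so for $d=2$ one may think of Wang tiles.

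Denote by $\delta_n(x)=\min_{y\in\Omega_{\mathcal F}}|\Delta(x,y)\cap B_n|/|B_n|$ the cost of repairing $x$ on $B_n$.

**Lemma 2.3 (Optimal Pairs).** *For every invariant measure $\mu$,*
$$
d_B(\mu,\mathcal M_{\mathcal F})=\sup_n\mathbb E_\mu[\delta_n]=\lim_n\mathbb E_\mu[\delta_n].
$$
*This value equals $\operatorname{dens}\Delta(x,y)$ for some stationary pair with $x\sim\mu$ and $y\in\Omega_{\mathcal F}$. We call such a pair* optimal.

*Proof.* Any stationary pair with $x\sim\mu$ and $y\in\Omega_{\mathcal F}$ satisfies $\mathbb E_\mu[\delta_n]\leq\operatorname{dens}\Delta(x,y)$. Conversely, choose $y$ realising $\delta_n(x)$ as a function of $x|_{B_n}$, and shift $(x,y)$ by an independent uniform vector of $B_n$. Along a suitable subsequence, these laws converge weakly to that of a stationary pair with $\operatorname{dens}\Delta(x,y)=\liminf_n\mathbb E_\mu[\delta_n]$. ∎

**Corollary 2.4.** *The function $f$ is non-decreasing and concave, with $f(0)=0$. In particular $f(t)\leq f(\varepsilon)\max(1,t/\varepsilon)$.*

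*Moreover, let $a,b\geq0$. Suppose that every $x$ whose defects have upper density $\eta$ is within $d_H$-distance $a\eta+b$ of $\Omega_{\mathcal F}$. Then $f(\varepsilon)\leq a\varepsilon+b$.*

*Proof.* By Lemma 2.3, the map $\mu\mapsto d_B(\mu,\mathcal M_{\mathcal F})$ is affine, which gives concavity. For the second part, we have $\limsup_n\delta_n(x)\leq a\eta+b$. We integrate this bound using Fatou's lemma and the ergodic theorem. ∎

**Remark 2.5 (Stability Requires Entropy).** Suppose that the SFT is stable, and that some $\nu\in\mathcal M_{\mathcal F}$ charges two letters. Comparing two independent samples of $\nu$ gives a constant $c>0$ with the following property. For each $\ell$, there are two globally admissible patterns on a cube of side $\ell$ that differ on at least $c\ell^d$ sites.

Fill the cubes of a randomly shifted grid with one or the other, by fair coin tosses. For large $\ell$, the resulting measure is within $c/100$ of $\mathcal M_{\mathcal F}$. Among the $2^n$ patchworks on a box of $n$ cubes, at least half are then within relative distance $c/50$ of a globally admissible pattern. Two patchworks close to the same pattern differ on at most $n/25$ cubes. Hence the SFT has positive entropy, which excludes the usual rigid hierarchical tilings.

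### 2.2. The Finite Extension Property

**Definition 2.6 (Finite Extension Property).** The SFT has the *finite extension property* (*FEP*) if there is $R$ such that every $x\in\mathcal A^{\mathbb Z^d}$ admits some $y\in\Omega_{\mathcal F}$ with $\Delta(x,y)\subset D(x)+B_R$.

The definition in [BMP18] asks that a pattern be globally admissible as soon as it has a locally admissible extension to a neighbourhood of fixed radius. By compactness, the two formulations are equivalent and do not depend on the choice of $\mathcal F$. Poirier and Salo [PS24] proved that the FEP gives dense periodic points. We only need the existence of one, and include the short argument.

**Proposition 2.7 ([PS24]).** *A non-empty SFT with the FEP contains a configuration with finite orbit.*

*Proof.* Put $r=R+\rho$, $t=2^dr+\rho$ and $\tau=2t+2\rho+1$. Tile $\mathbb Z^d$ by cubes of side $\tau$, and let $Q_1,\dots,Q_{2^d}$ be the unions of their classes modulo $2\tau\mathbb Z^d$. Start from a constant configuration $x^0$. To obtain $x^j$, repair $x^{j-1}$ as in Definition 2.6. Keep this repair only on the $t$-neighbourhood of one cube of $Q_j$, and repeat the change $2\tau$-periodically.

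No window meets two of these neighbourhoods, so
$$
D(x^j)\subset\big(D(x^{j-1})+B_r\big)\setminus\big(Q_j+B_{t-\rho}\big).
$$
A defect of $x^{2^d}$ in $Q_j$ would lie within $2^dr=t-\rho$ of a defect of $x^j$, which is impossible. ∎

## 3. Fast Stability is Linear Stability

Put $h=2\rho$, and define the *shells*
$$
H_i(p)=B_{(i+1)h}(p)\setminus B_{ih}(p),\qquad i\geq0.
$$
A window that meets $B_{ih}(p)$ is contained in $B_{(i+1)h}(p)$. Thus, when two locally admissible patterns defined on the latter ball agree on $H_i(p)$, we can copy one into the other on $B_{ih}(p)$ without creating a defect. We call this *splicing*.

**Definition 3.1 (Minimal Pair).** Let $R>h$. Two locally admissible patterns $(u,v)$ on $B_R$ form a *minimal pair* if $|\Delta(u,v)|\leq|\Delta(u,v')|$ for every locally admissible $v'$ equal to $v$ outside $B_{R-h}$. We say that $\mathcal F$ satisfies $(\mathrm L_R)$ if $u_0=v_0$ for every minimal pair on $B_R$.

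For a given $R$, this condition is a finite check.

**Theorem 3.2 (Gap Theorem).** *For a non-empty SFT of $\mathbb Z^d$, $d\geq2$, the following are equivalent.*

1. *The condition $(\mathrm L_R)$ holds for some $R$.*
2. *The SFT has the FEP.*
3. $f(\varepsilon)=O(\varepsilon)$.
4. $f(\varepsilon)=o(\varepsilon^{1-1/d})$.
5. $\liminf_{\varepsilon\to0}f(\varepsilon)\big/\big(\varepsilon/\ln\frac1\varepsilon\big)^{1-1/d}=0$.

The implication (2)⇒(3) follows from Corollary 2.4, and (3) implies both (4) and (5). We first prove (1)⇒(2), and then that each of (4) and (5) implies (1).

### 3.1. From the Local Criterion to the FEP

**Lemma 3.3.** *The condition $(\mathrm L_R)$ implies the FEP.*

*Proof.* Given $x$, let $y^n\in\Omega_{\mathcal F}$ realise $\delta_n(x)$. If $B_R(p)\subset B_n$ contains no defect of $x$, then the restrictions of $x$ and $y^n$ to $B_R(p)$ form a minimal pair, so $y^n_p=x_p$. Any limit point of $(y^n)$ is a suitable repair. ∎

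### 3.2. Optimal Repairs Rarely Travel Far

The starting point is that part of an optimal repair can be left undone. This only costs defects along the cut, so stability yields an isoperimetric inequality for the set of changes.

**Lemma 3.4 (Partial Repair).** *Let $(x,y)$ be an optimal pair and $S$ a random set, all jointly stationary. Let $z$ be equal to $x$ on $S$ and to $y$ elsewhere. Then*
$$
\operatorname{dens}\big(\Delta(x,y)\cap S\big)\leq f\big(\operatorname{dens}D(z)\big).
$$

*Proof.* We have $\mathbb E[\delta_n(x)]\leq\operatorname{dens}(\Delta(x,y)\setminus S)+\mathbb E[\delta_n(z)]$. By Lemma 2.3, the left side tends to $\operatorname{dens}\Delta(x,y)$, and the last term is at most $f(\operatorname{dens}D(z))$. ∎

Fix the constants $\kappa=|B_\rho|$ and $c=\frac12(31h)^{-d}$.

**Lemma 3.5 (Blow-Up).** *Assume (4) or (5). There is an integer $m\geq2$ for which no sequence satisfies*
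$$
cm^{1-d}\leq V_0\leq\dots\leq V_m\leq1\qquad\text{and}\qquad V_j\leq f\big(\kappa(V_{j+1}-V_j)\big)\quad\text{for all }j<m.
$$

*Proof.* Assume (4). Given $\eta>0$, choose $\varepsilon_\eta>0$ such that $f(\varepsilon)\leq\eta\varepsilon^{1-1/d}$ on $[0,\varepsilon_\eta]$. If $V_j\geq v$, then
$$
\kappa(V_{j+1}-V_j)\geq\min\big(\varepsilon_\eta,(v/\eta)^{d/(d-1)}\big).
$$
The number of indices $j<m$ with $v\leq V_j<2v$ is therefore at most
$$
1+\kappa v/\varepsilon_\eta+\kappa\eta^{d/(d-1)}v^{-1/(d-1)}.
$$
Summing over the values $v=2^icm^{1-d}\leq1$, $i\geq0$, gives
$$
m\leq C\ln m+2\kappa/\varepsilon_\eta+C\eta^{d/(d-1)}m,
$$
where $C$ depends on neither $\eta$ nor $m$. This fails if we take $\eta$ small and then $m$ large.

Assume now (5), and fix $\eta>0$. There are arbitrarily small $\varepsilon$ with $f(\varepsilon)\leq\varphi:=\eta(\varepsilon/\ell)^{1-1/d}$, where $\ell=\ln\frac1\varepsilon$. Let $m$ be the largest integer with $cm^{1-d}>\varphi$. For small $\varepsilon$, we have $\varepsilon\leq\varphi$ and $m\geq\frac12(c/\varphi)^{1/(d-1)}\geq2$.

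As $V_j>\varphi$, Corollary 2.4 gives $\kappa(V_{j+1}-V_j)\geq\varepsilon V_j/\varphi$. Hence
$$
\ln V_m\geq\ln\varphi+m\ln\Big(1+\frac{\varepsilon}{\kappa\varphi}\Big)\geq-\ell+\frac{m\varepsilon}{2\kappa\varphi}\geq\ell\left(\frac{c^{1/(d-1)}}{4\kappa\,\eta^{d/(d-1)}}-1\right).
$$
For small $\eta$, this contradicts $V_m\leq1$. ∎

From now on, assume (4) or (5) and fix this $m$. Put $R=15mh$ and $N=2R+1$. Let $\Lambda$ be a uniformly random translate of $N\mathbb Z^d$, so that the boxes $B_R(p)$, $p\in\Lambda$, tile the space. The *proportion* of a jointly stationary subset of $\Lambda$ is $N^d$ times its density.

Around each centre $p\in\Lambda$, we consider the three annuli $\bigcup_{a\leq i<a+4m}H_i(p)$ with $a=0,5m,10m$. We call them *inner*, *middle* and *outer*. An annulus is *crossed* by a pair $(x,y)$ if $\Delta(x,y)$ meets each of its shells.

**Lemma 3.6 (Few Crossings).** *Let $(x,y)$ be an optimal pair, jointly stationary with $\Lambda$. Fix one of the three types of annuli, and suppose that the annuli of this type contain no defect of $x$. Then the proportion of centres whose annulus is crossed is less than $1/4$.*

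*Proof.* Write $\Delta=\Delta(x,y)$. For $0\leq j\leq m$, put
$$
S_j=\bigcup_{p\in\Lambda}\ \bigcup_{a+m-j\leq i<a+3m+j}H_i(p),\qquad V_j=\operatorname{dens}(\Delta\cap S_j).
$$
If the proportion is at least $1/4$, then $V_0\geq\frac14\cdot2m/N^d\geq cm^{1-d}$.

For $j<m$, let $z$ be equal to $x$ on $S_j$ and to $y$ elsewhere, and consider a forbidden window of $z$. As $y$ is valid, this window meets $\Delta\cap S_j$, so it lies in $S_{j+1}$. As $x$ has no defect there, the window also meets $\Delta\setminus S_j$. Thus every defect of $z$ is within $\rho$ of $\Delta\cap(S_{j+1}\setminus S_j)$, and
$$
\operatorname{dens}D(z)\leq\kappa(V_{j+1}-V_j).
$$
By Lemma 3.4, the sequence $(V_j)$ contradicts Lemma 3.5. ∎

### 3.3. From Rarely to Never

It remains to show that a single long minimal repair can be reproduced in most boxes. We use Lemma 3.6 twice to achieve this, and a third time to reach a contradiction.

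**Proposition 3.7.** *The condition $(\mathrm L_R)$ holds for $R=15mh$.*

*Proof.* Suppose that $(u,v)$ is a minimal pair on $B_R$ with $u_0\neq v_0$. Then $\Delta(u,v)$ meets every shell in $B_R$. Otherwise, splicing $u$ into $v$ would give a strictly better competitor.

Below, we use the same names for the translates of $u$ and $v$ to a box $B_R(p)$. Whenever we complete a configuration into an optimal pair, we sample the repair conditionally on that configuration alone. All the objects thus remain jointly stationary.

*Step 1: many copies of $v$.* Let $x^1$ be equal to $v$ on every box, and complete it into an optimal pair. Its defects lie beyond the outer annuli. Call a centre *good* if its outer annulus is not crossed. By Lemma 3.6, good centres have proportion greater than $3/4$.

At each of them, splice $v$ into the repair along the first shell of agreement in the outer annulus. This gives $y^1\in\Omega_{\mathcal F}$, equal to $v$ on $B_{10mh}(p)$ for every good $p$.

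*Step 2: confining a second repair.* Obtain $x^2$ from $y^1$ by writing $u$ on $B_{(4m+1)h}(p)$ for every good $p$. The defects of $x^2$ lie in the shells $H_{4m}(p)$ and $H_{4m+1}(p)$. As $m\geq2$, they avoid both the inner and the middle annuli.

Complete $x^2$ into an optimal pair $(x^2,y^2)$. Call a centre *very good* if it is good and its middle annulus is not crossed by this pair. By Lemma 3.6, very good centres have proportion greater than $1/2$.

*Step 3: restoring $v$ costs no more.* Let $p$ be very good, and let $H_i(p)$ be the first shell of its middle annulus on which $y^2=x^2$. Both configurations equal $v$ on this shell. Write $|\cdot|_B$ for the number of points in $B=B_{ih}(p)$.

Splicing $y^2$ into $v$ gives a competitor in Definition 3.1, so
$$
|\Delta(u,v)|_B\leq|\Delta(u,y^2)|_B\leq|\Delta(u,x^2)|_B+|\Delta(x^2,y^2)|_B.
$$
At each site of $B$, the letter of $x^2$ is that of $u$ or that of $v$. Hence
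$$
|\Delta(u,v)|_B=|\Delta(u,x^2)|_B+|\Delta(x^2,v)|_B.
$$
It follows that $|\Delta(x^2,v)|_B\leq|\Delta(x^2,y^2)|_B$. Splice $v$ into $y^2$ on all these balls. We obtain $y^3\in\Omega_{\mathcal F}$, and the pair $(x^2,y^3)$ is still optimal.

On the inner annulus of a very good centre, this pair coincides with $(u,v)$, so the annulus is crossed. This happens for more than half of the centres, which contradicts Lemma 3.6. ∎

This completes the proof of Theorem 3.2. With Proposition 2.7, it gives a speed limit for aperiodic tilings.

**Corollary 3.8.** *If a non-empty SFT has no finite orbit, then $\limsup_{\varepsilon\to0}f(\varepsilon)/\varepsilon^{1-1/d}>0$. Moreover, there is $c'>0$ such that $f(\varepsilon)\geq c'\big(\varepsilon/\ln\frac1\varepsilon\big)^{1-1/d}$ for all small $\varepsilon$.*

**Remark 3.9 (The Threshold is Exact).** We cannot replace $o$ by $O$ in (4). Consider the SFT of edge sets of $\mathbb Z^d$ in which all degrees are even.

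By switching at most $d\ell$ edges per defect, we can move all odd vertices to $\ell\mathbb Z^d$. We can then remove them using only the lines of direction $e_1$ through $\ell\mathbb Z^d$. Hence $f(\varepsilon)\leq d\ell\varepsilon+\ell^{1-d}$.

Conversely, keep every other segment of length $\ell$ on these lines. The odd vertices form $\ell\mathbb Z^d$, and any repair switches a path of length of order $\ell$ near each of them. So $f(\varepsilon)=\Theta(\varepsilon^{1-1/d})$.

## 4. Aperiodic Tilings Can Withstand Arbitrary Noise

An SFT is *strongly aperiodic* if it is non-empty and none of its configurations has a non-zero period.

**Theorem 4.1 (Aperiodic Stability).** *For every $d\geq2$ and every rational $\theta\in(0,1-1/d]$, there is a strongly aperiodic SFT of $\mathbb Z^d$ such that*
$$
f(\varepsilon)=\varepsilon^{\theta}\exp\Big(O\Big(\sqrt{\ln\tfrac1\varepsilon}\,\ln\ln\tfrac1\varepsilon\Big)\Big).
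$$

Put $\gamma=d(1-\theta)\in[1,d)$. In our tiling, the state of a macro-tile of diameter $L$ will influence only about $L^\gamma$ sites, and macro-tiles will not need to be aligned. Each defect can then be handled separately up to the scale $L=\varepsilon^{-1/d}$, for a total cost of about $\varepsilon L^\gamma$. Everything above this scale is rewritten, for a cost of about $L^{\gamma-d}$.

In this section, $C$ denotes constants that do not depend on the scale.

### 4.1. Description of the Tileset

The levels of the hierarchy are the integers $k\geq k_0$, where $k_0$ will be chosen large. Their scales are $L_{k_0}=1$ and $L_{k+1}=2^kL_k$, so that $L_k\leq2^{k^2}$.

An *$L$-net* is a set $P\subset\mathbb Z^d$ whose points, called *nodes*, are at mutual distance at least $L$, and such that every site is at distance less than $L$ from $P$. Nets are exactly the maximal $L$-separated sets. The only $1$-net is $\mathbb Z^d$. When we speak of the nearest node, ties are broken lexicographically.

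The rules of all levels are checked by a single one-tape Turing machine $M$, defined below.

**Definition 4.2 (Level-$k$ Configuration).** A *level-$k$ configuration* $\xi=(P,x)$ is an $L_k$-net $P$ together with a *state* $x(p)\in\{0,1\}^{k^3}$ for each node. The *view* of $p$ is the list of the pairs $(p'-p,x(p'))$ for $p'\in P\cap B_{4L_k}(p)$, in lexicographic order and with fields of fixed length.

The node $p$ is *rejected* if $M$ rejects the input made of $k$, $L_k$ and this view. We write $D(\xi)$ for the set of rejected nodes, and call $\xi$ *valid* if it is empty.

A level-$k_0$ configuration is an ordinary configuration on $\mathcal A=\{0,1\}^{k_0^3}$. Our set $\mathcal F\subset\mathcal A^{B_4}$ consists of the rejected views at this level.

#### The Circuit of a Net

Fix $k$, and abbreviate
$$
L=L_k,\quad L'=L_{k+1},\quad s=(k+1)^3,\quad t=2^{\lfloor k/2\rfloor},\quad n=2^{\lfloor\gamma k/d\rfloor},\quad\mathbf 1=(1,\dots,1).
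$$
Consider the comb
$$
T=\{w\in\{0,\dots,n-1\}^d:\ s\text{ divides }w_1,\ \text{ or }\ w_2=\dots=w_d=0\}.
$$
It satisfies $n^d/s\leq|T|\leq n^d$. The *predecessor* of $w\in T\setminus\{0\}$ is obtained by decreasing its last non-zero coordinate by one, and belongs to $T$.

To an $L'$-net $Q$ we associate a circuit, made of *cells* that each have a location in $\mathbb Z^d$ and hold one symbol. Distinct cells may share a location. Each $q\in Q$ owns the following cells.

- **A register.** For $0\leq i<s$ and $w\in T$, there is a cell at $q+L(i\mathbf 1+w)$. The *root* cell, with $w=0$, holds the $i$-th bit of the state of $q$. Each other cell copies the cell with the same $i$ and the predecessor of $w$.
- **A space-time diagram.** For $0\leq i,j<t$, the cell at $q+L(i\mathbf 1+je_1)$ describes position $i$ at time $j$ in the run of $M$ on $k+1$, $L'$ and the view of $q$. Each row determines the next by the usual three-cell rule. We arrange that $M$ ends at position $0$ and idles there, so that the cell $(0,t-1)$ holds the *verdict*.
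- **Wires.** Let $q'\in Q\cap B_{4L'}(q)$, possibly equal to $q$. Its state occupies some positions $a,\dots,a+s-1$ of the input of this run. Take the path from $q'$ to $q+La\mathbf 1$ that adjusts the coordinates in order, by steps of length $L$, except for a possibly shorter last step in each coordinate. For each $i<s$, put a cell at every point of this path translated by $Li\mathbf 1$. The first one copies the $i$-th root of $q'$, and each other one copies the previous one. The last one feeds position $a+i$ of the first row of the diagram. The rest of this row is determined by $k$, $L$ and $Q$.

Thus each cell other than a root has one *equation*, which gives its symbol in terms of cells at distance at most $2L$. These equations determine all the symbols from the states of the nodes of $Q$.

For large $k$, both $s+n$ and $2t$ are at most $2^k/4$, and the input is shorter than $t$. The cells of $q$ then lie within $5L'$ of $q$, and their layout depends only on $Q\cap B_{4L'}(q)$.

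**Lemma 4.3 (Bounded Congestion).** *A ball $B_{3L}(p)$ contains at most $C$ cells. These cells and their equations can be computed from $Q\cap B_{10L'}(p)$, in coordinates relative to $p$, in time polynomial in $k$.*

*Proof.* The owners of these cells lie in $B_{6L'}(p)$. There are boundedly many of them, each with boundedly many neighbours, all in $B_{10L'}(p)$.

For a register cell at $q+Lz$, either $i\equiv z_1\pmod s$ or $i=z_2$. For a diagram cell at $q+Lz$, we have $(i,j)=(z_2,z_1-z_2)$. On a straight portion of a wire, a transverse coordinate confines $i$ to boundedly many values. The longitudinal coordinate then confines the step number. In each case, the candidates are found by arithmetic on integers of $O(k^2)$ bits. ∎

#### The Local Rules

Given an $L$-net $P$, the *host* of a cell is the node of $P$ nearest to its location. The state of $p\in P$ is meant to contain two things:

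- a *map* $Q_p=Q\cap B_{10L'}(p)$;
- the list of the cells hosted by $p$, each given by its name (owner, kind and indices) and its symbol.

All positions are written relative to $p$. By Lemma 4.3, this takes $O(k^2)$ bits. We fix a format in which such data have a unique representation on $k^3$ bits, and in which the all-zero word represents nothing.

On the view of $p$, the machine $M$ accepts exactly when the following conditions hold.

- **(R1)** All states in the view are well formed. The map $Q_p$ is $L'$-separated, and every site of $B_L(p)$ is at distance less than $L'$ from it.
- **(R2)** For every $p'$ in the view, $Q_p$ and $Q_{p'}$ agree on $B_{10L'}(p)\cap B_{10L'}(p')$.
- **(R3)** The cells listed by $p$ are exactly those that it hosts according to its map.
- **(R4)** The equations of these cells hold, each symbol being read in the list of its host. A missing symbol causes rejection.
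- **(R5)** Every verdict hosted by $p$ is an acceptance.

The cells involved lie in $B_{3L}(p)$, so their hosts can be identified from the view.

This description refers to the transition table of $M$ itself. As in [DRS12], Kleene's recursion theorem provides a machine that first writes down its own table and then performs these checks. By Lemma 4.3, it runs in time polynomial in $k$. The covering test in (R1) involves boundedly many boxes, so it only requires comparing their coordinates.

The program receives $k$ and $L$ as inputs and does not depend on $k_0$. We can therefore choose $k_0$ last. We take it so large that, for all $k\geq k_0$, the size conditions above hold, the states fit on $k^3$ bits, and $M$ stops in fewer than $t$ steps on all views of level $k+1$.

### 4.2. Encoding and Decoding

Let $P$ be an $L$-net and $\xi'=(Q,x')$ any level-$(k+1)$ configuration, valid or not. Evaluate the circuit of $Q$ on the states $x'$, and give each node of $P$ its map and its list. This defines a level-$k$ configuration $E_P(\xi')$. The state it gives to $p$ depends only on $P$ and $\xi'$ within distance $10L'$ of $p$.

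**Lemma 4.4 (Encoding).**

1. *The rejected nodes of $E_P(\xi')$ are the hosts of the verdicts of the rejected nodes of $\xi'$. The verdict of $q$ is hosted within $L'/8$ of $q$.*
2. *Given $P$ and $Q$, each $q\in Q$ has an* influence set *of at most $Ck^32^{\gamma k}$ nodes of $P\cap B_{6L'}(q)$. Changing the states of some nodes of $Q$ changes $E_P(\xi')$ only on the union of their influence sets.*

*Proof.* The conditions (R1)–(R4) hold by construction, and $tL\leq L'/8$. This gives the first point.

The state of $q$ only affects its register, its outgoing wires, and the diagrams of the nodes in its view. These have at most $sn^d+Cs2^k+Ct^2$ cells in total. The influence set consists of their hosts. ∎

The next lemma is where the freedom of the nets matters. A damaged net can be completed locally, whatever the shape of the damage.

**Lemma 4.5 (Decoding).** *For every level-$k$ configuration $\xi=(P,x)$, there is a level-$(k+1)$ configuration $\xi'$ such that:*

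- $D(\xi')\subset D(\xi)+B_{40L'}$;
- *$E_P(\xi')$ agrees with $\xi$ outside $D(\xi)+B_{40L'}$.*

*If $\xi$ is valid, then $\xi'$ is unique, and is read locally from the maps and the roots.*

*Proof.* Call *depth* of a site its distance to $D(\xi)$, divided by $L'$.

Let $q$ be a site of depth greater than $10$. We claim that either all nodes of $B_{10L'}(q)$ have $q$ in their map, or none does. Indeed, a node at distance at least $L$ from $q$ is within $2L$ of a node strictly closer to $q$. Any two nodes at distance less than $L$ from $q$ are also within $2L$ of each other. The claim follows from (R2).

Let $Q_0$ be the set of sites of depth greater than $10$ that belong to these maps. By (R1), it is $L'$-separated, and every site of depth greater than $12$ is at distance less than $L'$ from it. Extend $Q_0$ to an $L'$-net $Q$. The added nodes have depth at most $12$. Hence every $p\in P$ of depth greater than $22$ has the correct map $Q\cap B_{10L'}(p)$, and lists the correct cells by (R3).

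For $q\in Q$ of depth greater than $23$, read $x'(q)$ from the hosts of its roots. Choose the other states arbitrarily, and put $\xi'=(Q,x')$.

Suppose that $q\in Q$ has depth greater than $28$. The nodes in its view have depth greater than $23$, and the hosts of its cells have depth greater than $22$. By (R4), these cells hold the same symbols as in $E_P(\xi')$. By (R5), the node $q$ is not rejected.

Finally, a node $p\in P$ of depth greater than $34$ only hosts cells of such nodes $q$. Its state is therefore the one prescribed by $E_P(\xi')$. The last statement follows from the definition of $E_P$. ∎

**Lemma 4.6 (Existence).** *Every $L_k$-net $P$ carries a valid level-$k$ configuration.*

*Proof.* For $K>k$, take a translate of $L_K\mathbb Z^d$ at distance $L_K/2$ from the origin, with arbitrary states. Encode it down to $P$ through arbitrary nets. By Lemma 4.4, the rejected nodes lie within $\frac18\sum_{j\leq K}L_j\leq L_K/4$ of this lattice. They are thus at distance at least $L_K/4$ from the origin. We conclude by compactness, letting $K\to\infty$. ∎

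**Corollary 4.7.** *The SFT $\Omega_{\mathcal F}$ is strongly aperiodic.*

*Proof.* It is non-empty by Lemma 4.6. A valid configuration decodes uniquely into a valid configuration at every level. Any of its periods thus preserves an $L_k$-net for every $k$, so it is zero. ∎

### 4.3. The Speed of Convergence

Given nets $P_{k_0},\dots,P_{k-1}$, write $\Phi_k=E_{P_{k_0}}\circ\dots\circ E_{P_{k-1}}$. By iterating Lemma 4.4, the state of a level-$k$ node influences at most
$$
W_k:=\prod_{k_0\leq j<k}Cj^32^{\gamma j}\leq L_k^\gamma\,e^{O(k\ln k)}
$$
letters of the image by $\Phi_k$, all within distance $12L_k$ of the node.

**Proposition 4.8 (Upper Bound).** *For every $K\geq k_0$, we have $f(\varepsilon)\leq C2^{dK}W_K\,\varepsilon+W_KL_K^{-d}$.*

*Proof.* Let $x$ be any configuration, and let $\eta$ be the upper density of $D=D(x)$. Starting from $\xi_{k_0}=x$, Lemma 4.5 gives configurations $\xi_k$ on nets $P_k$. By induction, $D(\xi_k)\subset D+B_{80L_k}$.

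The configurations $\xi_k$ and $E_{P_k}(\xi_{k+1})$ have the same net, and they agree outside $D+B_{80L_{k+1}}$. This set contains at most $C2^{dk}$ nodes of $P_k$ per defect. Hence
$$
d_H\big(\Phi_k(\xi_k),\Phi_{k+1}(\xi_{k+1})\big)\leq C2^{dk}W_k\,\eta.
$$
By Lemma 4.6, there is a valid configuration $\zeta$ on the net $P_K$. Then $y=\Phi_K(\zeta)$ belongs to $\Omega_{\mathcal F}$. As $P_K$ has upper density at most $L_K^{-d}$, we have $d_H(\Phi_K(\xi_K),y)\leq W_KL_K^{-d}$. We sum these bounds and apply Corollary 2.4. ∎

**Proposition 4.9 (Lower Bound).** *For every $K\geq k_0$, we have $f(L_K^{-d})\geq L_K^{\gamma-d}\,e^{-O(K\ln K)}$.*

*Proof.* Take $P_k=L_k\mathbb Z^d$, and give every node of $P_K$ the ill-formed all-zero state. Encode this down into configurations $(P_k,x_k)$, and put $x=x_{k_0}$. Then $x$ is periodic. By Lemma 4.4, its defects have density at most $L_K^{-d}$.

Let $y\in\Omega_{\mathcal F}$ decode into the configurations $(P'_k,y_k)$. Let $Z_k$ be the set of nodes of $P_k$ that either are not in $P'_k$, or have different states in $x_k$ and $y_k$. We have $Z_K=P_K$ and $Z_{k_0}=\Delta(x,y)$.

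Consider $q\in Z_{k+1}$.

- If $q\notin P'_{k+1}$, then the hosts in $P_k$ of all its register cells belong to $Z_k$, because their maps contain $q$.
- Otherwise, the two states of $q$ differ on some bit $i$. The hosts in $P_k$ of the $|T|$ register cells holding this bit then belong to $Z_k$, because their lists give these cells the wrong symbol.

A node hosts at most $C$ cells. So the lower density of $Z_k$ is at least that of $Z_{k+1}$ multiplied by $2^{\gamma k}/(Ck^3)$.

Consequently, $\Delta(x,y)$ has lower density at least $L_K^{\gamma-d}e^{-O(K\ln K)}$, uniformly in $y$. By the ergodic theorem, the same bound holds for the distance between $\mathcal M_{\mathcal F}$ and the uniform measure on the orbit of $x$. ∎

*Proof of Theorem 4.1.* Choose $K$ such that $L_K^{-d}\leq\varepsilon<L_{K-1}^{-d}$. Since $\log_2L_K\sim K^2/2$, we have $K=O\big(\sqrt{\ln\frac1\varepsilon}\big)$. Moreover $\varepsilon^{-1/d}\leq L_K\leq2^K\varepsilon^{-1/d}$. Propositions 4.8 and 4.9 give $f(\varepsilon)=\varepsilon^{1-\gamma/d}e^{O(K\ln K)}$, and Corollary 4.7 gives aperiodicity. ∎

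Call $\liminf_{\varepsilon\to0}\ln f(\varepsilon)/\ln\varepsilon$ the *exponent* of an SFT. If $\mathcal F\neq\emptyset$, then $f(1)>0$, so the exponent is at most $1$ by concavity. Theorems 3.2 and 4.1 now give the following description.

**Corollary 4.10 (Only One Gap).** *The closure of the set of exponents of non-empty SFTs of $\mathbb Z^d$ with $\mathcal F\neq\emptyset$ is $[0,1-1/d]\cup\{1\}$. The largest exponent of an SFT without finite orbits is $1-1/d$.*

We do not know whether an aperiodic SFT can satisfy $f(\varepsilon)=O(\varepsilon^{1-1/d})$, with no subpolynomial factor.

## 5. Arithmetical Hierarchy of the Stability

Fix $d\geq2$. Let $P_{lin}$ be the set of finite families $\mathcal F$ that define a non-empty linearly stable SFT, and $P_{stab}$ the set of those that define a non-empty stable SFT. Both refer to arbitrary noise. We refer to Soare [Soa87] for the arithmetical hierarchy.

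### 5.1. Linear Stability is $\Sigma_1$-complete

The gap theorem gives linear stability a finite certificate, although its definition quantifies over all invariant measures.

**Theorem 5.1.** *The problem $P_{lin}$ is $\Sigma_1$-complete.*

*Proof.* By Theorem 3.2 and Proposition 2.7, we have $\mathcal F\in P_{lin}$ exactly when $(\mathrm L_R)$ holds for some $R$ and $\Omega_{\mathcal F}$ has a finite orbit. Both conditions are $\Sigma_1$.

Conversely, emptiness of an SFT $Y$ is $\Sigma_1$-complete [Ber66]. Add a new letter $0$, which cannot be adjacent to any old letter.

If $Y$ is empty, then by compactness every old letter lies within bounded distance of a defect. The constant configuration $0$ then witnesses the FEP. If $Y$ is non-empty, juxtapose a half-space of $Y$ and a half-space of zeros. This configuration has no repair within bounded distance of its defects, so the FEP fails. ∎

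### 5.2. $\Pi_3$-hard Construction

**Theorem 5.2.** *The problem $P_{stab}$ is $\Pi_3$-complete.*

We prove hardness here, and the upper bound in Subsection 5.3.

Finiteness of a computably enumerable set is $\Sigma_2$-complete. It is therefore $\Pi_3$-hard to decide whether all the sets of a uniformly enumerable family are finite. Let $J_i$ be the set of steps at which the $i$-th set receives a new element. For $i\leq k$, we can test whether $k\in J_i$ in time polynomial in $k$. We build an SFT that is stable exactly when every $J_i$ is finite.

#### 5.2.1. Description of the Tileset

Take the construction of Section 4 with $\gamma=1$. Each level-$k$ node $p$ now also carries *flags* $g_i(p)\in\{0,1,*\}$ for $0\leq i\leq k$. At level $k_0$, they are part of the letter. At all levels, we treat them as extra coordinates of the node, written next to its position in views and maps.

The *parent* of $p$ is the nearest node of level $k+1$, which $p$ finds in its map. We add two rules, for each $i\leq k$.

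- **(F1)** If $k\in J_i$, then $g_i(p)\neq*$.
- **(F2)** If the parent $q$ of $p$ has $g_i(q)\neq*$, then $g_i(p)=g_i(q)$.

The machine $M$ and its polynomial time bound can be computed from the family. Hence so can $k_0$ and $\mathcal F$.

Lemma 4.5 holds for flagged nets with the same proof, the added nodes receiving arbitrary flags. Lemma 4.4 holds too, except that the nodes violating (F1) or (F2) are also rejected.

Call a sequence of flagged nets *coherent* if it satisfies (F1) and (F2) everywhere. Each net of a coherent sequence carries a valid configuration. To see this, repeat the proof of Lemma 4.6 with the given nets below level $K$, and with all flags equal to $*$ on the top lattice. In particular, the SFT is non-empty.

#### 5.2.2. The Stable Case

**Proposition 5.3.** *If every $J_i$ is finite, then the SFT is stable.*

*Proof.* Fix a level $I$, and choose $K>I$ larger than all the elements of $J_0,\dots,J_I$. Let $x$ have a defect set $D$ of upper density $\eta$. Decode it into configurations $\xi_k$ on flagged nets $P_k$, as in Proposition 4.8.

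Call a node of $P_K$ *dirty* if it lies within $100L_K$ of $D$. The descendants of a node of $P_K$ lie within $2L_K$ of it. So if a node is not dirty, then it satisfies (F1), and its descendants have correct maps and satisfy both (F1) and (F2).

We change the flags as follows.

- All flags of index $i>I$ become $0$.
- Flags of index $i\leq I$ become $*$ above level $K$, and $0$ on the dirty nodes and their descendants.

The new sequence is coherent. At levels up to $I$, it is unchanged outside $D+B_{102L_K}$. Choose a valid configuration on the new flagged net of level $I$, and encode it through the new flagged nets into $y\in\Omega_{\mathcal F}$.

Outside $D+B_{CL_K}$, we have $x=\Phi_I(\xi_I)$, and the encodings with the old and the new flags coincide. There, $x$ and $y$ can differ only at sites influenced by the states of level $I$. Hence
$$
d_H(x,y)\leq CL_K^d\,\eta+W_IL_I^{-d}.
$$
By Corollary 2.4, $\lim_{\varepsilon\to0}f(\varepsilon)\leq W_IL_I^{-d}$. This bound tends to $0$ as $I\to\infty$. ∎

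#### 5.2.3. The Unstable Case

**Proposition 5.4.** *If some $J_i$ is infinite, then the SFT is not stable.*

*Proof.* Put $j=\max(i,k_0)$. By Lemma 4.5, there is a radius $r$ such that, in a valid configuration, the letters on $B_r(p)$ determine whether $p$ is a level-$j$ node and what its flags are.

For $b\in\{0,1\}$, let $x^b\in\Omega_{\mathcal F}$ have level-$j$ net $L_j\mathbb Z^d$, with all its flags equal to $b$. For a large multiple $\ell$ of $L_j$, let $x$ be the periodic checkerboard made of the restrictions of $x^0$ and $x^1$ to $\{0,\dots,\ell-1\}^d$. Its defects have density $O(1/\ell)$.

Let $y\in\Omega_{\mathcal F}$, and choose $k\in J_i$ with $L_k$ much larger than $\ell$. Consider a level-$k$ node $q$ of $y$. Any level-$j$ node of $y$ in $B_{L_k/4}(q)$ has its level-$(k-1)$ ancestor within $L_k/4+2L_{k-1}<L_k/2$ of $q$. It is thus a descendant of $q$. By (F1) and (F2), all these nodes have the same flag $g_i=b\neq*$.

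Now take a point $p\in L_j\mathbb Z^d$ of this ball such that $B_r(p)$ lies in a cube copied from $x^{1-b}$. Then $x$ and $y$ must differ somewhere on $B_r(p)$. For large $\ell$, such points have density at least $\frac14L_j^{-d}$ in the ball. The balls $B_{L_k/4}(q)$ are disjoint, and they cover a proportion of the space bounded below in terms of $d$.

Hence the lower density of $\Delta(x,y)$ is bounded below by a positive constant, independent of $y$ and $\ell$. The uniform measures on the orbits of the checkerboards witness instability. ∎

### 5.3. $\Pi_3$ Upper Bound on the Stability

**Proposition 5.5.** *The problem $P_{stab}$ is in $\Pi_3$.*

*Proof.* Non-emptiness is a $\Pi_1$ condition, so we may assume it. For $m\geq n$, let $\delta_{n,m}(x)$ be the normalised Hamming distance on $B_n$ from $x$ to the locally admissible patterns of $B_m$. This function is computable. By compactness, it increases to $\delta_n$ as $m\to\infty$. Lemma 2.3 thus gives
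$$
d_B(\mu,\mathcal M_{\mathcal F})=\sup_{m\geq n}\mathbb E_\mu[\delta_{n,m}].
$$

The conditions $\mu(0\in D)<\varepsilon$ and $\mathbb E_\mu[\delta_{n,m}]>\delta$ are weak-$*$ open. Moreover, the uniform measures on finite orbits are dense among the invariant measures of the full shift [GS22, Section 6.1]. Hence stability is equivalent to
$$
\forall\delta\in\mathbb Q_{>0},\ \exists\varepsilon\in\mathbb Q_{>0},\ \forall m\geq n,\ \forall\mu\text{ periodic},\quad\mu(0\in D)<\varepsilon\ \Longrightarrow\ \mathbb E_\mu[\delta_{n,m}]\leq\delta.
$$
All the quantifiers range over computable countable sets, and the final implication is decidable. ∎

Propositions 5.3, 5.4 and 5.5 together prove Theorem 5.2.
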